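\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ep}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Diffusion-limited aggregation is fractal\\ on mated-CRT maps and on the UIPQ}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
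\maketitle

\begin{abstract}
\emph{Diffusion-limited aggregation} (DLA) grows a cluster by attaching random walkers from infinity where they first touch it. The cluster is expected to have dimension strictly smaller than that of the surrounding space. We prove this for the $\gamma$-mated-CRT map, for every $\gamma\in(0,2)$, and for the uniform infinite planar quadrangulation (UIPQ). In these maps the ball of radius $r$ has $r^{d+o(1)}$ vertices, and we show that almost surely at most $r^{d-\delta}$ of them ever join the cluster, for a constant $\delta>0$.

Among random planar maps, such a gap was previously known only for spanning-tree-weighted maps, where DLA is exactly solvable. Our proof uses no exact solvability of DLA. It shows that the maps have bottlenecks at a positive proportion of scales, and that each bottleneck absorbs far more than its share of the particles.
\end{abstract}

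\tableofcontents

\section{Introduction}

\subsection{Overview}

In the DLA model of Witten and Sander~\cite{WS81}, particles arrive one at a time by random walk from infinity and stick to a growing cluster. Simulations on $\ZZ^2$ produce a branching set of dimension about $1.71$. The basic mathematical question is whether the cluster is really \emph{fractal}, meaning that it occupies a polynomially small proportion of a large ball. Kesten~\cite{Kes87} showed that the first $n$ particles stay within distance $O(n^{2/3})$ of the origin. In the other direction, to our knowledge, the trivial exponent $1/2$ has never been improved. The answer depends on the geometry: in the hyperbolic plane the cluster has positive upper density~\cite{Eld15}.

The same question is natural on random planar maps, the discrete models of $\gamma$-Liouville quantum gravity (LQG). Miller and Sheffield~\cite{MS16} observed that on spanning-tree-weighted maps DLA is a reshuffled loop-erased random walk, and proposed a quantum Loewner evolution as its scaling limit. Gwynne and Pfeffer~\cite{GP21} used this identity to prove that on those maps a cluster of $n$ particles has diameter $n^{2/d+o(1)}$, where $d$ is the volume growth exponent. The identity comes from Wilson's algorithm and is special to the spanning tree weighting. For mated-CRT maps, Mithal~\cite{Mit26} recently proved a bound of Kesten's type, namely that the diameter is $O(n^{1-\zeta})$ for some $\zeta>0$. We know of no nontrivial lower bound for these maps or for uniform maps.

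We consider two kinds of map. For $\gamma\in(0,2)$, let $(L,R)$ be a two-sided planar Brownian motion whose coordinates have correlation $-\cos(\pi\gamma^2/4)$. The \emph{$\gamma$-mated-CRT map} has vertex set $\ZZ$ and root $o=0$. Integers $x<y$ are adjacent if
\[
\max\Big\{\inf_{[x-1,x]}L,\ \inf_{[y-1,y]}L\Big\}\le \inf_{[x,y-1]}L
\]
or if the same is true of $R$. The edge is doubled when both conditions hold and $y-x>1$. The \emph{UIPQ} is the local limit of uniform rooted quadrangulations of the sphere~\cite{Kri05}, and its root $o$ is the origin of the root edge. Almost surely, the ball of radius $r$ has $r^{d+o(1)}$ vertices. Here $d$ is the dimension $d_\gamma>2$ of $\gamma$-LQG for the mated-CRT map~\cite[Theorem 1.6]{DG20}, and $d=4$ for the UIPQ~\cite{CD06,BC13}.

This paper proves that DLA is fractal on all of these maps. The mechanism is the following. A random planar map contains annuli which have few vertices but enclose many. The cluster can reach the enclosed region only by crossing the annulus. Once it has done so, any particle which gets to the middle of the annulus has a definite chance of sticking inside the annulus. So the annulus receives a definite share of the particles, however small its share of the vertices. A typical vertex lies inside logarithmically many such annuli, and the resulting losses multiply to a power of $r$.

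To carry this out we need crossing estimates for random walk which lose only constant factors at each scale. For mated-CRT maps these come from the work of Gwynne, Miller and Sheffield on harmonic functions~\cite{GMS19}. For the UIPQ we derive them from the spatial Markov property. That argument uses the exploration along a random walk introduced by Benjamini and Curien~\cite{BC13}, and the theorem of Curien and Marzouk~\cite{CM20} that every Markovian exploration is roughly a metric ball. The losses are multiplied by means of a square-root inequality of the kind used by Bourgain~\cite{Bou87} to bound the dimension of harmonic measure.

\subsection{Basic notation}

Unless said otherwise, a graph $G$ is infinite, connected and locally finite, and may have multiple edges. Its vertex set is $V$. We write $\cB_r(v)$ for the set of vertices within graph distance $r$ of $v$, and $\cB_r^\bullet(v)$ for its union with the finite components of its complement. Euclidean disks are denoted by $B_r(z)$. For a simple random walk $X$, the set of vertices visited from time $s$ to time $t$, inclusive, is $X[s,t]$.

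A random rooted graph $(G,o)$ is \emph{unimodular} if it satisfies the mass transport principle
\[
\EE\sum_{v\in V}f(G,o,v)=\EE\sum_{v\in V}f(G,v,o)
\]
for each measurable isomorphism-invariant $f\ge0$. Events indexed by $\ep$ hold with \emph{polynomially high probability} if their complements have probability $O(\ep^a)$ for some $a>0$. Real numbers used as numbers of steps are rounded up.

\subsection{Setup}

Let $G$ be recurrent and let $A\subset V$ be finite. Run a simple random walk from a distant vertex $x$ until it hits $A$. There are two usual ways of choosing the vertex to attach. Under the \emph{site rule} it is the first vertex on the walk which is adjacent to $A$. Under the \emph{edge rule} it is the last vertex on the walk before $A$ is hit. Fix either rule, and let $\omega_x^A$ be the law of this vertex.

\begin{defn}
\emph{DLA} on $(G,o)$ is a sequence $\{o\}=A_0\subset A_1\subset\cdots$ in which $A_{n+1}$ is $A_n$ together with one new vertex. Given $(G,o)$ and $A_0,\dots,A_n$, the law of the new vertex is a limit of $\omega_x^{A_n}$ along a sequence of vertices $x$ tending to infinity. We set $A_\infty=\bigcup_nA_n$.
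\end{defn}

Our results hold for any choice of these limits, so we will not need to know that harmonic measure from infinity is unique.

\subsection{Main results}

\begin{thm}[Mated-CRT maps]\label{thm-crt}
For each $\gamma\in(0,2)$ there is $\delta=\delta(\gamma)>0$ such that DLA on the $\gamma$-mated-CRT map a.s.\ satisfies
\[
|A_\infty\cap\cB_r(o)|\le r^{d_\gamma-\delta}\qquad\text{for all large }r .
\]
\end{thm}

\begin{thm}[UIPQ]\label{thm-uipq}
There is $\delta>0$ such that DLA on the UIPQ a.s.\ satisfies
\[
|A_\infty\cap\cB_r(o)|\le r^{4-\delta}\qquad\text{for all large }r .
\]
\end{thm}

Both theorems concern the final cluster, so they say that all but a polynomially small proportion of the vertices are never occupied. Since $A_n\subset A_\infty$ and $|A_n|=n+1$, they give a lower bound for the growth rate.

\begin{cor}[Growth rate]
In either setting, a.s.\ for all large $n$ the set $A_n$ contains a vertex at graph distance at least $n^{1/(d-\delta)}$ from $o$.
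\end{cor}

For mated-CRT maps, this and~\cite{Mit26} show that neither of the trivial growth exponents $1/d$ and $1$ is correct. We do not prove that a growth exponent exists, and our $\delta$ is not explicit. The method says nothing about $\ZZ^2$, which has no bottlenecks. Both theorems are cases of a criterion for unimodular graphs (Theorem~\ref{thm-criterion}) which does not assume planarity.

\subsection{Outline}

Section~\ref{sec-prelim} recalls the known results that we use. It then defines screens and bottlenecks and states our main estimate for the maps, Proposition~\ref{prop-many}, which does not involve DLA. In Section~\ref{sec-dla} we assume this estimate and deduce the theorems. The estimate is proved for mated-CRT maps in Section~\ref{sec-crt} and for the UIPQ in Section~\ref{sec-uipq}. These last two sections can be read independently.

\section{Preliminaries}\label{sec-prelim}

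\subsection{Background on mated-CRT maps and LQG}

The mated-CRT map is unimodular because its law is invariant under translations of $\ZZ$. It is a.s.\ recurrent~\cite[Theorem 1.4]{GMS19}.

We use its embedding from~\cite{DMS21}, as described in~\cite[Sections 1.2 and 1.4]{GMS19}. Let $h$ be a $\gamma$-quantum cone in the circle average embedding, and let $\mu$ be its LQG area measure. On the unit disk, $h$ has the law of $h'-\gamma\log|\cdot|$, where $h'$ is a whole-plane Gaussian free field (GFF). Let $\eta$ be an independent space-filling SLE$_{16/\gamma^2}$, parameterized by $\mu$-mass with $\eta(0)=0$. The \emph{cells} $\eta([x-\ep,x])$, $x\in\ep\ZZ$, cover $\CC$ and have mass $\ep$ each. For every $\ep>0$, their adjacency graph $\cG^\ep$, rooted at $0$, has the law of the mated-CRT map.

For $D\subset\CC$, let $\cV(D)$ be the set of vertices whose cells meet $D$. Adjacent cells intersect, and $\cV(D)$ is connected in $\cG^\ep$ when $D$ is a disk. In the next lemma, probabilities for the walk are conditional on $(h,\eta)$.

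\begin{lem}\label{lem-gms}
There are $\beta,p>0$ and $s\in(0,1/10]$, depending only on $\gamma$, such that each of the following holds with polynomially high probability. The rate is uniform over $z\in B_{1/4}(0)$ and $r\in[\ep^\beta,1/8]$.
\begin{enumerate}
\item[(i)] Every cell meeting $B_{1/2}(0)$ has diameter at most $\ep^\beta$.
\item[(ii)] From each vertex of $\cV(B_{4sr}(z))$, the walk hits $\cV(\bdy B_{sr}(z))$ before $\cV(\bdy B_r(z))$ with probability at least $1/2$.
\item[(iii)] From each vertex of $\cV(B_r(z))$, with probability at least $p$ the range of the walk disconnects $\cV(\bdy B_{r/2}(z))$ from $\cV(\bdy B_{2r}(z))$ before the walk hits the latter set.
\end{enumerate}
Moreover, for each small enough $\beta'>0$, with polynomially high probability
\begin{equation}\label{eq-mass}
\mu(B_{\ep^{\beta'}}(0))\ge\ep^{1/2}\qquad\text{and}\qquad\mu(B_{1/2}(0))\le\ep^{-1}.
\end{equation}
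\end{lem}

Assertions (i), (ii) and (iii) are Lemmas 2.7, 3.8 and 3.11 of~\cite{GMS19}. The first bound in~\eqref{eq-mass} follows from Lemma 2.8 there. The second holds because $\mu(B_{1/2}(0))$ has a finite moment of small positive order.

The following is a special case of~\cite[Lemma 3.1(2)]{GM20}.

\begin{lem}\label{lem-annuli}
Let $r_k=1000^{-k}$. For $k\ge1$, let $E_k$ be an event determined by the restriction of $h'$ to $\{r_k/2<|z|<65r_k\}$, modulo additive constant. If $\inf_k\PP[E_k]>0$, then there are $a,b,C>0$ such that for every $m$, with probability at least $1-Ce^{-am}$, at least $bm$ of $E_1,\dots,E_m$ occur.
\end{lem}

\subsection{Background on the UIPQ and peeling}\label{sec-peeling}

The UIPQ is a.s.\ recurrent~\cite{GGN13} and satisfies $\EE|\cB_r(o)|=O(r^4)$~\cite{CD06,Men10}. It is a local limit of finite maps rooted at a uniform oriented edge. Its law therefore becomes unimodular when weighted by a constant multiple of $1/\deg(o)$. We write $\PP^{\mathrm u}$ for the weighted law.

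A quadrangulation of \emph{half-perimeter} $\ell$ is a rooted planar map $\fu$ whose root face has degree $2\ell$ and whose other faces have degree $4$. The root face need not be simple. Its vertex set is denoted by $\bdy\fu$. We use three laws on such maps.
\begin{itemize}
\item The Boltzmann law $\PP^{(\ell)}$ gives a finite map with $k$ inner faces a probability proportional to $12^{-k}$.
\item The pointed law $\PP^{(\ell)}_\bullet$ is $\PP^{(\ell)}$ weighted by the number of vertices, with a uniform vertex marked.
\item The law $\PP^{(\ell)}_\infty$ is the local limit of uniform maps as $k\to\infty$. The UIPQ has law $\PP^{(2)}_\infty$.
\end{itemize}

We use Budd's peeling process~\cite{Bud16}, described in terms of the unexplored part of the map. Let $\fu_0$ be infinite or pointed. At each step an algorithm selects an edge on the root face of $\fu_n$ and deletes it. If the edge is not a bridge, then a quadrangle merges with the root face and the half-perimeter increases by one. If it is a bridge, then the map falls into two components. We keep the infinite or marked component as $\fu_{n+1}$, and reveal and \emph{discard} the other. The algorithm may use independent randomness and everything revealed so far, including the corners of the root face at which the deleted edges were attached. It may not otherwise depend on $\fu_n$.

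Let $P_n$ be the half-perimeter of $\fu_n$, let $I_n$ be the set of discarded vertices, and let $J_n=I_n\cup\bdy\fu_n$. The sets $I_n$ and $J_n$ increase with $n$, and $J_n$ is connected. All edges at vertices of $I_n$ have been revealed by step $n$. No edge at a vertex outside $J_n$ has been deleted. Let $T_\ell$ be the first time that $P_n=\ell$. Since $P_{n+1}\le P_n+1$, the half-perimeter skips no value on its way up.

The following facts can be found in~\cite{Bud16} and in the book~\cite{Cur23}; see also~\cite{CLG17}.

\begin{enumerate}
\item[(P1)] \emph{Markov property.} Under $\PP^{(\ell)}_\infty$, given the exploration up to a stopping time $n$, the map $\fu_n$ has law $\PP^{(P_n)}_\infty$. Each discarded component has the Boltzmann law given its half-perimeter, independently of everything else revealed and of the component kept. The same holds with $\bullet$ in place of $\infty$. The law of $(P_n,|I_n|)_{n\ge0}$ does not depend on the algorithm.

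\item[(P2)] \emph{Change of measure.} On $\{P_n\ge1\}$, the law of the first $n$ steps under $\PP^{(\ell)}_\bullet$ has density $\ell/P_n$ with respect to their law under $\PP^{(\ell)}_\infty$. This is because the two explorations are Doob transforms by the functions $4^{-\ell}\binom{2\ell}{\ell}$ and $2\ell\,4^{-\ell}\binom{2\ell}{\ell}$.

\item[(P3)] \emph{Volume.} Under $\PP^{(\ell)}$, the number of vertices divided by $\ell^2$ converges in law, and in mean value, to a positive integrable random variable $\xi$ with unbounded support. In particular these ratios are uniformly integrable.

\item[(P4)] \emph{Scaling limit.} For the UIPQ, $(n^{-2/3}P_{nt},n^{-4/3}|I_{nt}|)_{t\ge0}$ converges in law in the Skorokhod topology. The first coordinate of the limit is a spectrally negative $3/2$-stable process conditioned to stay positive. The second is the running sum of its squared jumps, each multiplied by an independent copy of $\xi$.
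\end{enumerate}

We use (P4) through the following consequences, which hold as $\ell\to\infty$.
\begin{enumerate}
\item[(a)] $\ell^{-3/2}T_\ell$ is tight. So is $\ell^{-3/2}$ times the first step at which a component with half-perimeter in $[\ell,2\ell]$ is discarded.
\item[(b)] For fixed $K$, the maxima of $|\log(P_n/\ell)|$ and of $\ell^{-2}|I_n|$ over $n\in[T_\ell,T_\ell+K\ell^{3/2}]$ are tight.
\item[(c)] For fixed $M$, with probability bounded away from zero, during $[T_\ell,T_\ell+\ell^{3/2}]$ the half-perimeter stays in $(\ell/2,2\ell)$ and $|I_n|$ increases by more than $M\ell^2$.
\end{enumerate}

\begin{thm}[Curien and Marzouk]\label{thm-round}
For each $\ep>0$ there is $K$ such that, for every peeling algorithm on the UIPQ and all large $n$,
\[
\PP\big[\cB_{n^{1/3}/K}(o)\subset I_n\subset J_n\subset\cB_{Kn^{1/3}}(o)\big]\ge1-\ep .
\]
\end{thm}

This is the main theorem of~\cite{CM20} in the case of quadrangulations. It is stated there for the filled balls $\cB^\bullet$. The two forms are equivalent because $r^{-1}$ times the largest distance from $o$ to a vertex of $\cB_r^\bullet(o)$ is tight~\cite{CM20,CLG16}.

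\subsection{Screens and bottlenecks}

Let $U\subset U'$ be finite sets of vertices in a graph. A \emph{barrier} for $(U,U')$ is a subset of $U'\setminus U$ which meets every path from $U$ to $V\setminus U'$. A walk started in $U'\setminus U$ \emph{traces a barrier} if the set of vertices that it visits before first leaving $U'\setminus U$ is a barrier.

\begin{defn}
Let $q\in(0,1)$. The pair $(U,U')$ is a \emph{$q$-screen} if it has a barrier $\Gamma$ such that the walk started from any vertex of $\Gamma$ traces a barrier with probability at least $q$.
\end{defn}

A $q$-screen remains a $q$-screen if $U$ is made smaller or $U'$ is made larger. The next lemma lets us check the definition using a single starting point.

\begin{lem}\label{lem-two}
Suppose that for some $x\in U'\setminus U$, the walk from $x$ has the following property with probability at least $2q$: there are times $t'\le t$ such that $X[0,t']$ and $X[t',t]$ are both barriers. Then $(U,U')$ is a $q$-screen.
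\end{lem}

\begin{proof}
For $y\in U'\setminus U$, let $g(y)$ be the probability that the walk from $y$ traces a barrier. Let $\zeta$ be the first time that the walk is at a vertex with $g<q$. If the property holds with $\zeta\le t'$, then the walk started afresh at time $\zeta$ traces a barrier. By the strong Markov property this has probability at most $q$. So with positive probability the property holds with $\zeta>t'$. In that case $X[0,t']$ is a barrier on which $g\ge q$.
\end{proof}

\begin{defn}
A \emph{$q$-bottleneck} around $v$ is a chain $U_0\subset U_1\subset U_2\subset U_3$ of finite connected sets containing $v$, such that each $(U_i,U_{i+1})$ is a $q$-screen and
\[
|U_3\setminus U_0|\le\tfrac q{32}\,|U_3| .
\]
A sequence of bottlenecks is \emph{nested} if the set $U_3$ of each one is contained in the set $U_0$ of the one before. Given $q$ and $\alpha>0$, a vertex is \emph{$N$-good} if there is a nested sequence of at least $\alpha\log N$ $q$-bottlenecks around it, all of whose sets have between $N^\alpha$ and $N$ vertices.
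\end{defn}

The middle screen of a bottleneck will be used to absorb DLA particles. The other two will be used to organize the bottlenecks around different vertices into a single tree.

\begin{prop}\label{prop-many}
For each mated-CRT map, and for the UIPQ, there are $q,\alpha\in(0,1)$ such that
\begin{equation}\label{eq-many}
\PP[o\text{ is $N$-good}]\ge1-N^{-\alpha}\qquad\text{for all large }N .
\end{equation}
\end{prop}

\section{Estimates for DLA}\label{sec-dla}

In this section we prove the following criterion and combine it with Proposition~\ref{prop-many}.

\begin{thm}\label{thm-criterion}
Let $(G,o)$ be unimodular. Assume that a.s.\ $G$ is recurrent and $|\cB_r(o)|\le r^{d+o(1)}$, where $d$ is a constant, and that~\eqref{eq-many} holds for some $q,\alpha\in(0,1)$. Then there is $\delta=\delta(q,\alpha,d)>0$ such that a.s.\ $|A_\infty\cap\cB_r(o)|\le r^{d-\delta}$ for all large $r$.
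\end{thm}

\subsection{A screen absorbs a definite share of the particles}

In this subsection the recurrent graph $G$ is deterministic.

\begin{lem}\label{lem-absorb}
Let $(U,U')$ be a $q$-screen with $o\notin U'$, and let $k\ge4/q$. With probability at least $1-e^{-q^2k/8}$, either $|A_\infty\cap U'|<k$ or
\begin{equation}\label{eq-absorb}
|A_\infty\cap U|\le(1-q/2)\,|A_\infty\cap U'| .
\end{equation}
\end{lem}

\begin{proof}
Let $A$ be a finite connected set which contains $o$ and meets $U$. It contains a path from $U$ to $V\setminus U'$, so it meets every barrier. Start a walk at a distant vertex $x\notin U'$. Let $T$ be the time at which it is at the vertex to be attached. Let $\sigma$ be its hitting time of the barrier $\Gamma$ from the definition of a screen, and let $\pi$ be the probability that $T\ge\sigma$. Under either rule, the event $\{T\ge\sigma\}$ is determined by the walk up to time $\sigma$, and on this event the walk has not hit $A$ by time $\sigma$.

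Given this event, with probability at least $q$ the walk goes on to trace a barrier. It then hits $A$ before leaving $U'\setminus U$, so $X_T\in U'\setminus U$. On the other hand, $X_T\in U$ is possible only if $T\ge\sigma$. Hence $\omega_x^A(U'\setminus U)\ge q\pi$ and $\omega_x^A(U)\le(1-q)\pi$, which gives
\begin{equation}\label{eq-share}
\omega_x^A(U'\setminus U)\ge q\,\omega_x^A(U') .
\end{equation}
This inequality passes to limits as $x\to\infty$.

Call a particle attached in $U'$ a \emph{success} if it is attached in $U'\setminus U$, or if it is the first particle attached in $U$. Condition on the past and on the next particle being attached in $U'$. Then it is a success with probability at least $q$. Indeed, this is certain if the cluster does not yet meet $U$, and otherwise it follows from~\eqref{eq-share}.

Let $Z_n=|A_n\cap U'|$ and let $S_n$ be the number of successes so far. By Hoeffding's lemma,
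\[
\exp\big(q(qZ_n-S_n)-q^2Z_n/8\big)
\]
is a supermartingale started from $1$. Its final value is at least $e^{q^2k/8}$ on the event that $Z_\infty\ge k$ and $S_\infty\le3qZ_\infty/4$. So this event has probability at most $e^{-q^2k/8}$. Off this event, if $Z_\infty\ge k$ then
\[
|A_\infty\cap(U'\setminus U)|\ge S_\infty-1\ge\tfrac34qZ_\infty-1\ge\tfrac12qZ_\infty .\qedhere
\]
\end{proof}

\subsection{A counting lemma for nested partitions}

Let $\Lambda$ be a finite set and let $A\subset\Lambda$. Let $\cP_0,\dots,\cP_T$ be partitions of $\Lambda$, each refining the one before, with $\cP_T$ the partition into singletons. Write $S_t(v)$ for the block of $\cP_t$ containing $v$. We say that $v$ has \emph{$m$ drops} if there are times $s_1\le t_1\le s_2\le\dots\le s_m\le t_m$ such that for each $j$,
\begin{equation}\label{eq-drop}
|S_{t_j}(v)\cap A|\le(1-\tfrac q2)\,|S_{s_j}(v)\cap A|
\qquad\text{and}\qquad
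|S_{t_j}(v)|\ge(1-\tfrac q{32})\,|S_{s_j}(v)| .
\end{equation}

\begin{lem}\label{lem-count}
At most $e^{-qm/16}|\Lambda|$ elements of $A$ have $m$ drops.
\end{lem}

\begin{proof}
Set $\Phi(S)=(|S|\,|S\cap A|)^{1/2}$. For $S\in\cP_t$ which meets $A$, let
\[
a_t(S)=\Phi(S)^{-1}\sum_{S'\in\cP_{t+1},\ S'\subset S}\Phi(S') .
\]
By the Cauchy--Schwarz inequality, $a_t(S)\in(0,1]$. Give each block $S\in\cP_t$ which meets $A$ the weight $\Phi(S)\prod_{u<t}a_u(S_u)^{-1}$, where $S_u$ is the block of $\cP_u$ containing $S$. By the definition of $a_t$, the total weight does not depend on $t$. Comparing $t=T$ with $t=0$ gives
\begin{equation}\label{eq-weights}
\sum_{v\in A}\ \prod_{u<T}a_u(S_u(v))^{-1}=\sum_{S\in\cP_0}\Phi(S)\le|\Lambda| .
\end{equation}

Fix $v\in A$, and put
\[
x_u=\frac{|S_{u+1}(v)\cap A|}{|S_u(v)\cap A|},\qquad y_u=\frac{|S_{u+1}(v)|}{|S_u(v)|} .
\]
Applying Cauchy--Schwarz to the sub-blocks other than $S_{u+1}(v)$, we get
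\begin{align*}
a_u(S_u(v))&\le\sqrt{x_uy_u}+\sqrt{(1-x_u)(1-y_u)}\\
&\le1-\frac{1-x_u}2+\frac{1-x_u}4+(1-y_u)
\le\exp\Big(-\frac{1-x_u}4+(1-y_u)\Big).
\end{align*}
Taking sums and products over $u\in[s_j,t_j)$, we see from~\eqref{eq-drop} that
\[
\sum(1-x_u)\ge1-\prod x_u\ge\frac q2
\qquad\text{and}\qquad
\sum(1-y_u)\le-\log\prod y_u\le\frac q{16} .
\]
So each drop contributes a factor of at least $e^{q/16}$ to the term of $v$ in~\eqref{eq-weights}. All other factors are at least $1$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm-criterion}]
It suffices to let $r$ run through powers of $2$. Put
\[
N=\lfloor\sqrt r\rfloor,\qquad m=\lceil\alpha\log N\rceil,\qquad\Lambda=\cB_{2r}(o),
\]
and fix a small $\ep>0$. Almost surely $|\Lambda|\le r^{d+\ep}$ for large $r$. By Markov's inequality and the Borel--Cantelli lemma, non-negative random variables indexed by $r$ are a.s.\ eventually at most $r^\ep$ times their means. We use this fact twice.

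\step{Step 1: most vertices are good.}
Let each vertex $v$ which is not $N$-good and satisfies $|\cB_r(v)|\le r^{d+\ep}$ send unit mass to every vertex of $\cB_r(v)$. By~\eqref{eq-many} and mass transport, the expected mass received by $o$ is at most $r^{d+\ep}N^{-\alpha}$. Since $\cB_r(v)\subset\Lambda$ for $v\in\cB_r(o)$, a.s.\ for large $r$ at most $r^{d+2\ep}N^{-\alpha}$ vertices of $\cB_r(o)$ fail to be $N$-good.

Let $W$ be the set of $N$-good vertices in $\cB_r(o)\setminus\cB_N(o)$. Then a.s.\ for large $r$,
\begin{equation}\label{eq-bad}
|\cB_r(o)\setminus W|\le r^{d+2\ep}N^{-\alpha}+N^{d+\ep}.
\end{equation}
From now on we condition on $(G,o)$. For each $v\in W$, fix $m$ nested bottlenecks around $v$ as in the definition of a good vertex. Their sets are connected and have at most $N$ vertices, so they are contained in $\Lambda\setminus\{o\}$.

\step{Step 2: the middle screens absorb particles.}
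Apply Lemma~\ref{lem-absorb}, with $k=(\log r)^2$, to the screen $(U_1,U_2)$ of each chosen bottleneck. There are at most $m|\Lambda|$ of these. By a union bound and Borel--Cantelli, a.s.\ for large $r$ every chosen bottleneck satisfies
\begin{equation}\label{eq-alternative}
|A_\infty\cap U_2|<(\log r)^2\qquad\text{or}\qquad|A_\infty\cap U_1|\le(1-q/2)\,|A_\infty\cap U_2| .
\end{equation}

\step{Step 3: a random family of partitions.}
Let $Y$ be a simple random walk from $o$, independent of the DLA. Partition $V$ into the singletons of $Y[0,t]$ and the components of $G\setminus Y[0,t]$. Let $\cP_t$ be the restriction of this partition to $\Lambda$. Each $\cP_t$ refines the one before, and by recurrence $\cP_t$ eventually consists of singletons.

Call a chosen bottleneck around $v$ \emph{aligned} if there are times $s\le t$, between the hitting times of $U_3$ and $U_0$ by $Y$, such that
\begin{equation}\label{eq-aligned}
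U_2\subset S_s(v)\subset U_3\qquad\text{and}\qquad U_0\subset S_t(v)\subset U_1 .
\end{equation}
The walk hits the barrier $\Gamma$ of the screen $(U_2,U_3)$ before it hits $U_2$. From there, with probability at least $q$ it traces a barrier for $(U_2,U_3)$. When it has done so, the connected set $U_2$ is still unvisited, so the first pair of inclusions in~\eqref{eq-aligned} holds. By recurrence the walk later hits the barrier $\Gamma$ of $(U_0,U_1)$, and the same reasoning applies there.

Thus, given $Y$ up to its hitting time of $U_3$, the bottleneck is aligned with probability at least $q^2$. Whether it is aligned is determined by $Y$ up to its hitting time of $U_0$. Since the bottlenecks around $v$ are nested, the number of aligned ones stochastically dominates a binomial variable with parameters $m$ and $q^2$. It is less than $q^2m/2$ with probability at most $e^{-q^2m/8}$. Therefore, a.s.\ for large $r$, all but $r^\ep e^{-q^2m/8}|\Lambda|$ vertices of $W$ have at least $q^2m/2$ aligned bottlenecks.

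\step{Step 4: conclusion.}
Put $A=A_\infty\cap\Lambda$, and let $v\in A\cap W$ have at least $q^2m/2$ aligned bottlenecks. There are two cases.

Suppose first that one of these bottlenecks satisfies the first alternative in~\eqref{eq-alternative}. Since $|U_0|\ge N^\alpha$, it follows from~\eqref{eq-aligned} that $v$ lies in a block $S$ with $|S\cap A|\le(\log r)^2N^{-\alpha}|S|$. The maximal blocks with this property, taken over all times, are disjoint. So there are at most $(\log r)^2N^{-\alpha}|\Lambda|$ such vertices $v$.

Otherwise, each aligned bottleneck around $v$ satisfies
\begin{gather*}
|S_t(v)\cap A|\le|U_1\cap A|\le(1-\tfrac q2)|U_2\cap A|\le(1-\tfrac q2)|S_s(v)\cap A|,\\
|S_t(v)|\ge|U_0|\ge(1-\tfrac q{32})|U_3|\ge(1-\tfrac q{32})|S_s(v)| .
\end{gather*}
The intervals $[s,t]$ for successive bottlenecks occur in order, so $v$ has at least $q^2m/2$ drops. By Lemma~\ref{lem-count} there are at most $e^{-q^3m/32}|\Lambda|$ such vertices.

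Altogether, a.s.\ for large $r$,
\[
|A_\infty\cap W|\le r^{d+\ep}\Big(r^\ep e^{-q^2m/8}+(\log r)^2N^{-\alpha}+e^{-q^3m/32}\Big).
\]
We have $m\ge\frac\alpha3\log r$ for large $r$. Adding~\eqref{eq-bad} and taking $\ep$ small, depending only on $q$, $\alpha$ and $d$, proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-crt} and~\ref{thm-uipq}]
For the mated-CRT map, apply Theorem~\ref{thm-criterion} with $d=d_\gamma$, using Proposition~\ref{prop-many}. For the UIPQ, apply it under $\PP^{\mathrm u}$ with $d=4$. This law is equivalent to that of the UIPQ and has bounded density, so~\eqref{eq-many} holds for it with a smaller $\alpha$. The volume bound follows from $\EE|\cB_r(o)|=O(r^4)$ by Borel--Cantelli along powers of $2$.
\end{proof}

\section{Bottlenecks in the mated-CRT map}\label{sec-crt}

In this section we prove Proposition~\ref{prop-many} for $\cG^\ep$. Every Euclidean annulus which is not too small will give a screen, and the fluctuations of $\mu$ will supply the volume condition. Fix $\beta'\in(0,\beta/2]$ small enough for~\eqref{eq-mass}, and write $U(r)=\cV(B_r(0))$.

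\begin{lem}\label{lem-crt-screen}
There is $q=q(\gamma)>0$ such that $(U(r/2),U(2r))$ is a $q$-screen with polynomially high probability, uniformly over $r\in[\ep^{\beta'},1/8]$.
\end{lem}

\begin{proof}
Let $s$ and $p$ be as in Lemma~\ref{lem-gms} and put $b=sr/4$. Choose equally spaced points $z_1,\dots,z_M$ on $\bdy B_r(0)$, with consecutive points at distance at most $b/4$ and with $M$ depending only on $s$. With polynomially high probability, assertion (i) of Lemma~\ref{lem-gms} holds, and at every $z_j$ assertion (ii) holds with radius $r/4$ and assertion (iii) holds with radius $3b/2$. We work on this event. Cells then have diameter much smaller than $b$.

Start the walk in $\cV(B_{4b}(z_j))$. With probability at least $p/2$ it completes the following \emph{round}. It first reaches $\cV(\bdy B_b(z_j))$, and then disconnects $\cV(\bdy B_{3b/4}(z_j))$ from $\cV(\bdy B_{3b}(z_j))$ before hitting the latter set. Throughout the round it visits only cells contained in $B_{r/4}(z_j)$, and these belong to $U(2r)\setminus U(r/2)$. The round ends at a cell contained in $B_{3b}(z_j)\subset B_{4b}(z_{j+1})$, with indices taken modulo $M$. So the next round can begin at once.

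Let $\Gamma=\cV(\bdy B_r(0))$. The cells along any path in $\cG^\ep$ have connected union, so $\Gamma$ is a barrier. From any vertex of $\Gamma$, the walk completes a round at each of the $M$ points with probability at least $q=(p/2)^M$.

When this happens, the walk has traced a barrier. Indeed, consider a path from $U(r/2)$ to the complement of $U(2r)$. The union of its cells contains a point of $\bdy B_r(0)$, which is within distance $b/4$ of some $z_j$. This union therefore meets both $\bdy B_{3b/4}(z_j)$ and $\bdy B_{3b}(z_j)$. Hence the path contains a vertex visited during the round at $z_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-many} for mated-CRT maps]
Let $q$ be as in Lemma~\ref{lem-crt-screen}, let $r_k=1000^{-k}$, and define
\[
E_k=\Big\{\mu\big(\{r_k<|z|<65r_k\}\big)\le\tfrac q{32}\,\mu\big(\{r_k/2<|z|<r_k\}\big)\Big\}.
\]
On the unit disk, $\mu$ is $|z|^{-\gamma^2}$ times the LQG measure of $h'$. So $E_k$ is determined by $h'$ modulo additive constant on $\{r_k/2<|z|<65r_k\}$. By scale invariance, its probability does not depend on $k$.

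This probability is positive. To see this, add to $h'$ a large multiple of a smooth non-negative bump function supported in $\{r_k/2<|z|<r_k\}$. This makes $E_k$ likely. By the Cameron--Martin theorem it changes the law of $h'$, modulo additive constant, to an equivalent one.

Let $m$ be the largest integer with $r_m\ge\ep^{\beta'}$. By Lemmas~\ref{lem-gms}, \ref{lem-annuli} and~\ref{lem-crt-screen} and a union bound, there is a constant $c>0$ such that the following all hold with polynomially high probability.
\begin{itemize}
\item At least $c\log\ep^{-1}$ of the events $E_1,\dots,E_m$ occur.
\item For all $1\le k\le m$ and $i\in\{0,1,2\}$, the pair $(U(4^ir_k),U(4^{i+1}r_k))$ is a $q$-screen.
\item The bounds~\eqref{eq-mass} and assertion (i) of Lemma~\ref{lem-gms} hold.
\end{itemize}

Suppose that $E_k$ occurs, and set $U_i=U(4^ir_k)$ for $0\le i\le3$. These sets are connected and contain the root. The cells of $U_3\setminus U_0$ lie in $B_{65r_k}(0)\setminus B_{r_k}(0)$, while the cells of $U_0$ cover $B_{r_k}(0)$. Each cell has mass $\ep$, and a.s.\ the circle $\bdy B_{r_k}(0)$ has mass zero. Hence $|U_3\setminus U_0|\le\frac q{32}|U_0|$, and the chain is a $q$-bottleneck.

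The bottlenecks for different $k$ are nested. By~\eqref{eq-mass}, their sets have between $\ep^{-1/2}$ and $\ep^{-2}$ vertices. Since the law of $(\cG^\ep,0)$ does not depend on $\ep$, we may take $\ep=N^{-1/2}$. This gives~\eqref{eq-many} for small enough $\alpha$.
\end{proof}

\section{Bottlenecks in the UIPQ}\label{sec-uipq}

In this section we prove Proposition~\ref{prop-many} for the UIPQ.

\subsection{Outline of the proof}

The main task is to find one screen at a given scale with probability bounded below. By Lemma~\ref{lem-two}, it is enough to make a random walk circle a ball twice without hitting it and without going far away. Theorem~\ref{thm-round}, applied to the exploration along the walk, prevents the walk from going far away first. To keep the walk away from the ball, we center the ball at a typical vertex of a component which the walk has cut off, and then explore toward that vertex. Mass transport moves the center to the root. This is done in Section~\ref{sec-one}, after a preliminary estimate in Section~\ref{sec-away}. In Section~\ref{sec-iterate} we use the Markov property to repeat the construction at logarithmically many scales.

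\subsection{Every exploration moves away from the boundary}\label{sec-away}

\begin{lem}\label{lem-away}
There are $K,K_*>1$ such that the following holds for all large $\ell$ and every peeling algorithm. Let $n=K\ell^{3/2}$. With $\PP^{(\ell)}_\bullet$-probability at least $1/(2K_*)$, we have $P_n\in[\ell/K_*,K_*\ell]$, and every vertex within distance $\sqrt\ell$ of $\bdy\fu_0$ in $\fu_0$ has been discarded by step $n$.
\end{lem}

\begin{proof}
The event is determined by the first $n$ steps. By (P2), it suffices to show that it has $\PP^{(\ell)}_\infty$-probability at least $1/2$.

Consider first a fixed algorithm on the UIPQ. By (a) and Theorem~\ref{thm-round}, there is $K_1$ such that $J_{T_\ell}\subset\cB_{K_1\sqrt\ell}(o)$ with probability at least $0.8$ for large $\ell$. By Theorem~\ref{thm-round} again, there is $K$ such that $\cB_{(K_1+1)\sqrt\ell}(o)\subset I_n\subset I_{T_\ell+n}$ with probability at least $0.9$. By (b), there is $K_*$ such that $P_{T_\ell+n}\in[\ell/K_*,K_*\ell]$ with probability at least $0.9$. None of these constants depends on the algorithm.

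Distances in the UIPQ are at most distances in $\fu_{T_\ell}$. So for large $\ell$, with probability at least $0.6$, the event in the lemma holds for the map $\fu_{T_\ell}$ and the $n$ steps following $T_\ell$. By (P1) this map has law $\PP^{(\ell)}_\infty$.

Now suppose that the desired bound fails for a sequence $\ell_j\to\infty$ and algorithms $\mathcal A_j$. The half-perimeter increases by at most one per step. So, after thinning the sequence, the time intervals $[T_{\ell_j},T_{\ell_j}+K\ell_j^{3/2}]$ are disjoint. A single algorithm on the UIPQ which follows $\mathcal A_j$ during the $j$th interval then contradicts the previous paragraph.
\end{proof}

\subsection{A screen at one scale}\label{sec-one}

Let $X$ be a simple random walk on the UIPQ started from $o$. We \emph{peel along $X$} as follows. Whenever the walk is at a vertex of $\fu_n$, delete edges at this vertex, one at a time, until it has been discarded. Whenever the walk is at a discarded vertex, all edges there are known, and we let it take a step. This is a valid algorithm with two properties:
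\begin{equation}\label{eq-walk}
\begin{gathered}
\text{every deleted edge has an endpoint which the walk has visited;}\\
\text{up to peeling step $n$, the walk has visited only vertices of $J_n$.}
\end{gathered}
\end{equation}
Note that any edge with exactly one endpoint in $\fu_n$, or exactly one endpoint in a given discarded component, has been deleted.

A set \emph{surrounds} $U$ if it meets every infinite simple path starting in $U$. We say that $X$ \emph{circles $U$ twice by time $t$} if for some $t'\le t$ both $X[0,t']$ and $X[t',t]$ surround $U$. This property is preserved if $t$ is increased or $U$ is made smaller.

\begin{lem}\label{lem-outward}
For each $\ep>0$ there is $K$ such that for all large $R$, with probability at least $1-\ep$, the walk circles $\cB_R(o)$ twice before leaving $\cB_{KR}(o)$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm-round} we can choose deterministic $n_1<n_2$ and $R'$, and a constant $K$, such that with probability at least $1-\ep$,
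\[
\cB_R(o)\subset I_{n_1}\subset J_{n_1}\subset\cB_{R'}(o)
\qquad\text{and}\qquad
\cB_{R'+1}(o)\subset I_{n_2}\subset J_{n_2}\subset\cB_{KR}(o).
\]
Let $t_i$ be the time of the walk at peeling step $n_i$. An infinite simple path from $\cB_R(o)$ has an edge from $I_{n_i}$ to $\fu_{n_i}$. By~\eqref{eq-walk}, this edge has an endpoint in $X[0,t_i]$. For $i=2$, both of its endpoints lie outside $\cB_{R'}(o)$, which contains $X[0,t_1]$. So the path meets both $X[0,t_1]$ and $X[t_1,t_2]$. Finally, $X[0,t_2]\subset J_{n_2}\subset\cB_{KR}(o)$.
\end{proof}

\begin{prop}\label{prop-one}
There are $q,c,K>0$ such that for all large $r$, the pair $(\cB_r(o),\cB^\bullet_{Kr}(o))$ is a $q$-screen with probability at least $c$.
\end{prop}

\begin{proof}
Constants $c_i$ and $K_i$ below do not depend on $r$. Let $K_*$ be as in Lemma~\ref{lem-away} and put $\ell_0=\lceil K_*r^2\rceil$. Peel along $X$. Let $\tau$ be the first step at which a component $\ff$ with half-perimeter $\ell\in[\ell_0,2\ell_0]$ is discarded. By (a), we can choose $K_1$ with $\PP[\tau\le K_1r^3]\ge1/2$.

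On the event $\{\tau\le K_1r^3\}$, let $Z$ be the number of vertices $v$ of $\ff$ such that $X$ circles $\cB_r(v)$ twice before hitting it. Set $Z=0$ otherwise.

\step{Step 1: $\EE Z\ge c_1r^4$.}
Condition on $\ell$, on the walk and the exploration up to step $\tau$, and on the whole map apart from $\ff$. By (P1), $\ff$ has law $\PP^{(\ell)}$. By (P3), its expected number of vertices is at least a constant times $r^4$. So it suffices to show that if $(\ff,v)$ is given the pointed law $\PP^{(\ell)}_\bullet$, then the marked vertex $v$ is counted with probability bounded below.

Let $t_1$ be the time of the walk at step $\tau$. By~\eqref{eq-walk} and the exploration rule, $X[0,t_1]$ avoids $\ff\setminus\bdy\ff$. Continue the walk, and peel $\ff$ along it, now keeping the component of $v$. The rest of the map is known, and by recurrence the walk keeps returning to the unexplored part. So this is a valid algorithm for $\ff$.

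By Lemma~\ref{lem-away}, with probability at least $1/(2K_*)$ this algorithm reaches, after a prescribed number of steps, a component $\ff'$ such that
\begin{itemize}
\item $\ff'$ has half-perimeter $\ell'\ge\ell/K_*\ge r^2$, and
\item $\ff'$ has no vertex within distance $\sqrt\ell$ of $\bdy\ff$ in $\ff$.
\end{itemize}
Let $t_2$ be the time of the walk at that step. Apply (P1), and then Lemma~\ref{lem-away} to $\ff'$ with any algorithm. The marked vertex is never discarded. So with conditional probability at least $1/(2K_*)$, it is at distance greater than $\sqrt{\ell'}\ge r$ from $\bdy\ff'$ in $\ff'$. In that case $\cB_r(v)\subset\ff'\setminus\bdy\ff'$, and hence $X[0,t_2]$ avoids $\cB_r(v)$.

Consider an infinite simple path from $\cB_r(v)$. It leaves $\ff$ along an edge deleted by step $\tau$, so it meets $X[0,t_1]$. It also leaves $\ff'$ along a deleted edge, and this edge has an endpoint in $X[0,t_2]$. Since $\ff'$ is far from $\bdy\ff$, both endpoints of this edge lie in $\ff\setminus\bdy\ff$. They were therefore not visited by time $t_1$, and the path meets $X[t_1,t_2]$. Thus $v$ is counted with probability at least $1/(2K_*)^2$.

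\step{Step 2: confining the walk.}
The variable $Z$ is at most the number of vertices of $\ff$. By (P3), $r^{-4}Z$ is uniformly integrable. So there is $\ep>0$ such that $\EE[Z\mathbf 1_E]\ge c_1r^4/2$ for every event $E$ of probability at least $1-\ep$.

We take $E$ to be the event that all of the following hold, where $R=K_2r$.
\begin{itemize}
\item $J_{K_1r^3}\subset\cB_{R-r}(o)$.
\item The walk circles $\cB_R(o)$ twice before leaving $\cB_{K_3R}(o)$.
\item $|\cB_{2R}(o)|\le K_4r^4$ and $\deg(o)\le K_4$.
\end{itemize}
By Theorem~\ref{thm-round}, Lemma~\ref{lem-outward} and Markov's inequality, we can choose $K_2$, $K_3$ and $K_4$, in this order, so that $\PP[E]\ge1-\ep$. Put $K=(K_3+1)K_2$.

Suppose that $E$ occurs and that $v$ is counted by $Z$. Then $\cB_r(v)\subset\cB_R(o)$ and $|\cB_R(v)|\le K_4r^4$. Consider the first time by which $X$ has circled $\cB_r(v)$ twice. Up to this time the walk has not hit $\cB_r(v)$, and it has stayed in $\cB_{K_3R}(o)\subset\cB^\bullet_{Kr}(v)$.

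Every component of the complement of $\cB^\bullet_{Kr}(v)$ is infinite. So a subset of $\cB^\bullet_{Kr}(v)\setminus\cB_r(v)$ which surrounds $\cB_r(v)$ is a barrier for the pair $(\cB_r(v),\cB^\bullet_{Kr}(v))$. Hence the walk has the property in Lemma~\ref{lem-two} for this pair.

\step{Step 3: moving the center to the root.}
Let $g(x,v)$ be the probability, given the map, that the walk from $x$ has the property in Lemma~\ref{lem-two} for $(\cB_r(v),\cB^\bullet_{Kr}(v))$. Define
\[
f(x,v)=g(x,v)\,\mathbf 1\{x\in\cB_R(v),\ |\cB_R(v)|\le K_4r^4\}.
\]
By Step 2,
\[
\EE\Big[\mathbf 1_{\{\deg(o)\le K_4\}}\sum_vf(o,v)\Big]\ge c_1r^4/2 .
\]
The density of $\PP^{\mathrm u}$ is bounded below on $\{\deg(o)\le K_4\}$. Mass transport now gives
\[
c_2r^4\le\EE^{\mathrm u}\sum_vf(o,v)=\EE^{\mathrm u}\sum_xf(x,o)\le K_4r^4\,\EE^{\mathrm u}\Big[\max_xg(x,o)\Big].
\]
The density of $\PP^{\mathrm u}$ is also bounded above, and $g\le1$. So there is $c_3>0$ such that $\max_xg(x,o)\ge c_3$ with $\PP$-probability at least $c_3$. Lemma~\ref{lem-two} completes the proof, with $q=c_3/2$.
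\end{proof}

\subsection{Proof of Proposition~\ref{prop-many} for the UIPQ}\label{sec-iterate}

From now on we use the algorithm which always deletes the root edge of $\fu_n$, the next root being chosen by a fixed rule. We first restate Proposition~\ref{prop-one} in a form that can be iterated. The constant $q$ is the one from that proposition.

\begin{lem}\label{lem-markov-screen}
There are $c,K,C>0$ such that for all large $\ell$, the following holds with $\PP^{(\ell)}_\infty$-probability at least $c$, where $n=K\ell^{3/2}$. The pair $(\bdy\fu_0,I_n)$ is a $q$-screen in $\fu_0$, we have $|J_n|\le C\ell^2$, and $P_j\in[\ell/C,C\ell]$ for all $j\le n$. Moreover, these properties can be guaranteed by an event of probability at least $c$ which depends only on the first $n$ steps.
\end{lem}

\begin{proof}
Explore the UIPQ. Let $c_0$ and $K_0$ be the constants $c$ and $K$ of Proposition~\ref{prop-one}. By (a) and Theorem~\ref{thm-round}, we can choose $r$ to be a large constant times $\sqrt\ell$, and then choose $K$, so that with probability at least $1-c_0/4$,
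\[
J_{T_\ell}\subset\cB_r(o)\qquad\text{and}\qquad\cB_{K_0r}(o)\subset I_{T_\ell+n} .
\]
The complement of $I_{T_\ell+n}$ is connected and infinite, so the second inclusion also holds for the filled ball. By (b), we can choose $C$ so that with probability at least $1-c_0/4$, the half-perimeter stays in $[\ell/C,C\ell]$ during $[T_\ell,T_\ell+n]$ and $|I_{T_\ell+n}|+2P_{T_\ell+n}\le C\ell^2$.

By Proposition~\ref{prop-one} and the monotonicity of screens, with probability at least $c_0/2$ these bounds hold and $(J_{T_\ell},I_{T_\ell+n})$ is a $q$-screen. Vertices outside $J_{T_\ell}$ have all of their edges in $\fu_{T_\ell}$. So the last statement is equivalent to the corresponding statement in $\fu_{T_\ell}$, with inner set $\bdy\fu_{T_\ell}$. This map has law $\PP^{(\ell)}_\infty$ by (P1).

Finally, the screen property involves only edges at discarded vertices. These edges are known after $n$ steps, as is the bound $|I_n|+2P_n$ for $|J_n|$.
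\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-many} for the UIPQ]
\step{Step 1: a trial at one scale.}
For large $L$, we define a trial which starts at time $T_L$ and has four stages. Let $M$ be a large constant, to be chosen below.

In the first stage we ask that during the next $L^{3/2}$ steps, the half-perimeter stays in $(L/2,2L)$ and more than $ML^2$ vertices are discarded. In each of the other three stages we ask for the event of Lemma~\ref{lem-markov-screen} in the current unexplored map. By (c), (P1) and that lemma, all four stages succeed with conditional probability at least $c_1=c_1(M)>0$, given the exploration up to $T_L$.

Suppose that they do. Let $n_0<n_1<n_2<n_3$ be the times at which the stages end, and put $U_i=J_{n_i}$. These sets are connected and contain $o$. Each $(U_i,U_{i+1})$ is a $q$-screen, by the equivalence noted in the previous proof and because $I_{n_{i+1}}\subset J_{n_{i+1}}$.

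The half-perimeter is at most $2C^3L$ throughout the trial. Hence $|U_3\setminus U_0|\le C'L^2$, where $C'$ depends only on $C$. Also $|U_0|\ge ML^2$. We choose $M\ge\max\{1,32C'/q\}$, and then the chain is a $q$-bottleneck around $o$.

\step{Step 2: many scales.}
Fix an integer $\lambda>2C^3$ and put $L_k=\lambda^k$. Run a trial from each time $T_{L_k}$, and stop it as a failure if the half-perimeter reaches $L_{k+1}$. This rule does not affect successful trials, and it ensures that the $k$th trial is decided by time $T_{L_{k+1}}$.

For large $m$, the number of successes among $k\in(m,2m]$ therefore stochastically dominates a binomial variable with parameters $m$ and $c_1$. It is at least $c_1m/2$ with probability at least $1-e^{-c_1m/8}$. Listed from the largest scale to the smallest, the resulting bottlenecks are nested. Their sets have at least $L_m^2$ vertices and are contained in $J_{T_L}$, where $L=L_{2m+1}$.

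\step{Step 3: the largest set.}
The half-perimeter skips no value on its way up. So the time that it takes to reach $L$ from any value in $[2,L)$ is stochastically dominated by $T_L$, and from the value $1$ it moves to $2$ in one step. By (a) and the Markov property, $L^{-3/2}T_L$ has a geometric tail. Hence $\EE T_L=O(L^{3/2})$.

By (P1) and (P3), each step before $T_L$ discards $O(L^2)$ vertices in conditional expectation. Therefore $\EE|J_{T_L}|=O(L^{7/2})$.

Given $N$, let $m$ be the largest integer with $L_{2m+1}^4\le N$. By Markov's inequality, $\PP[|J_{T_L}|>N]=O(N^{-1/8})$. Moreover, $m$ is at least a constant times $\log N$, and $L_m^2$ is at least a fixed positive power of $N$. Together with Step 2, this gives~\eqref{eq-many} for small enough $\alpha$.
\end{proof}

\appendix
\section{Index of notation}

\begin{itemize}
\item $A_n$, $A_\infty$: the DLA clusters; $\omega_x^A$: the law of the attached vertex; Section 1.3.
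\item $\cB_r(v)$, $\cB_r^\bullet(v)$: graph ball and filled ball; $B_r(z)$: Euclidean disk; Section 1.2.
\item $\cG^\ep$, $\mu$, $\cV(D)$: embedded mated-CRT map, LQG measure, cells meeting $D$; Section 2.1.
\item $\fu_n$, $P_n$, $I_n$, $J_n$, $T_\ell$: the peeling process; Section~\ref{sec-peeling}.
\item Barrier, screen, bottleneck, $N$-good vertex: Section 2.3.
\end{itemize}

\end{document}
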